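# Which minimizer? Limit shapes in the neutral region of the five-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the five-vertex model with turn weight $r<1$, the variational principle of de Gier, Kenyon and Watson says only that the height function is close to *some* minimizer of the surface tension. They conjectured that there is no limit shape where the minimizers disagree. We show, for all boundary conditions, that only a compact set of extreme minimizers can occur, and that these solve an explicit first-order equation. For a general class of boundary conditions we prove convergence to the least minimizer, which disproves the conjecture in general. For the hexagon we prove a second variational principle that selects among the minimizers. In particular, the boxed plane partition in the regular hexagon has a deterministic limit for $1/3\le r<1$ and an explicit random limit for $r<1/3$.

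## 1. Setting and results

### The model

Fix $0<r<1$, and put $p=r^2$ and $\mathbf 1=e_1+e_2$. Label each face of $\mathbb Z^2$ by its lower-left vertex. For a finite vertex set $V$, a *height function* is an integer function on the faces touching $V$ such that
$$H(z-\mathbf 1)\le H(z-e_i)\le H(z)\le H(z-\mathbf 1)+1\qquad(z\in V,\ i=1,2).\tag{1}$$
Its level lines are vertex-disjoint paths going north and west. A face is *interior* if its four vertices lie in $V$. A boundary condition prescribes $H$ on the other faces. The five-vertex measure gives weight $r$ to each turn of a path.

Call $z\in V$ a *corner* if $H(z)>\max_iH(z-e_i)$, that is, if a path turns from west to north at $z$. The two kinds of turn alternate along a path, so the measure is proportional to $p^{\#\text{corners}}$. The *half-turn* $H\mapsto-H(-\,\cdot\,)$ preserves the model and exchanges the two kinds of turn.

Let $U$ be a piecewise smooth Jordan domain and $u$ a function on $\partial U$. A function $h\in C(\overline U)$ is *admissible* if it extends $u$ and is locally Lipschitz with gradient in
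$$\mathcal N=\{(s,t):s,t\ge0,\ s+t\le1\}.$$
We assume that one exists. A *discretization* is a sequence of sets $V_n$, equal to $nU\cap\mathbb Z^2$ outside an $o(n)$ boundary layer, with boundary conditions whose rescalings converge uniformly to $u$. We write $h_n=H_n(n\,\cdot)/n$ for the interpolated random height function, and use the uniform norm. Put
$$K=\{(s,t)\in\mathcal N: st\ge p(1-s)(1-t)\},\qquad \Gamma=\{(s,t)\in\mathcal N: st=p(1-s)(1-t)\}.$$
The set $K$ of *neutral slopes* is convex, and $\Gamma$ is its set of extreme points.

### Previous results

We use two results of de Gier, Kenyon and Watson [1]. For the first see also Kenyon and Prause [2, §2]. For the second see also Lammers and Tassy [3], whose proof does not need monotonicity.

**(ST)** After subtracting an affine function, the surface tension $\sigma$ is continuous, convex and nonnegative on $\mathcal N$, and vanishes exactly on $K$. Its Hessian is positive definite on $\operatorname{int}\mathcal N\setminus K$. Its inward normal derivative is $-\infty$ on the two open legs $s=0$ and $t=0$ of $\mathcal N$. (In the notation of [1, §§4–5], $\partial_t\sigma=-B(w)\to-\infty$ as $t\to0$.)

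**(VP)** Let $\mathcal M$ be the set of admissible minimizers of $\int_U\sigma(\nabla h)$. Then $\operatorname{dist}(h_n,\mathcal M)\to0$ in probability.

Changes in the boundary layer do not affect (VP). Indeed, it can be applied conditionally in smooth subdomains, and any competitor $\tilde h$ to a limit $h$ is approximated in energy by $\operatorname{median}(\tilde h-\delta,h,\tilde h+\delta)$, which equals $h$ near $\partial U$.

The set $\mathcal M$ is compact and convex. It is closed under $\wedge$ and $\vee$, because the energies of $h\wedge\tilde h$ and $h\vee\tilde h$ add up to those of $h$ and $\tilde h$. It therefore has a least element $h^-$ and a greatest element $h^+$. We call $W=\{h^-<h^+\}$ the *neutral region*. It was conjectured in [1], and again in [2], that the surface stays random there.

To my knowledge, (VP) has remained the best limit-shape theorem in $W$. The explicit solutions in [1, 2, 4] describe the region where $\sigma$ is strictly convex. The papers [5–8] concern partition functions, free energies and boundary correlations. For the ferroelectric six-vertex model, Aggarwal [9] excluded ergodic Gibbs measures with interior neutral slope, and Reshetikhin and Sridhar [10] derived a Burgers-type equation in a special setting.

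### New results for general domains

**Theorem A.** There is a compact set $\mathcal E\subset\mathcal M$, depending only on $(r,U,u)$, such that $\operatorname{dist}(h_n,\mathcal E)\to0$ in probability for every discretization. Every $h\in\mathcal E$ has the following properties.

1. $\nabla h\notin K\setminus\Gamma$ almost everywhere outside the set on which all admissible functions coincide.
2. $h_xh_y=r^2(1-h_x)(1-h_y)$ almost everywhere in $W$.
3. $h$ is an extreme point of $\mathcal M$.

In particular, $\mathcal E$ is nowhere dense in $\mathcal M$ whenever $W\ne\emptyset$.

For example, if $u$ is affine with slope in $\operatorname{int}K$, then the plane is a minimizer, but the surface stays a macroscopic distance from it.

**Theorem B.** Suppose that each boundary condition of the discretization admits a configuration with no west-to-north turn. Then $h_n\to h^-$ in probability. If instead each admits a configuration with no north-to-west turn, then $h_n\to h^+$.

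The first hypothesis holds whenever $V_n$ is the region between two up-right lattice paths with common endpoints, and all level lines enter northwards and leave westwards. One can then route every line first north and then west.

### New results for the hexagon

Fix $a,b,c>0$ and let $A,B,C$ be the integer parts of $an,bn,cn$. There are $C$ paths, the $k$th running from $(A+k,k)$ to $(k,B+k)$. A boundary condition also prescribes the direction in which each path enters its first vertex and leaves its last.

Among the first $k$ paths, let $E_1(k)$ count those that enter westwards, and $E_2(k)$ those that leave northwards. We also allow the *free* model, in which no directions are prescribed and the end vertices carry no weight. For it we set $E_1(k)=E_2(k)=k/2$. Assume that $E_i(\lfloor ny\rfloor)/n\to\vartheta_i(y)$. This always holds along subsequences.

An admissible $h$ corresponds to a nondecreasing function $\Pi_h:(0,a)\times(0,b)\to[0,c]$ by
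$$\Pi_h(v)=\sup\{k\in[0,c]:h(v+k\mathbf 1)\ge k\}.$$
Write $\Pi^\pm=\Pi_{h^\pm}$, and put
$$\gamma(x,y)=\frac{p(x+y)+2\sqrt{pxy}}{1-p},\qquad \xi_*=(c-\gamma(a,b))_+,\qquad S(m)=(1+m)\log(1+m)-m\log m .$$
Let $\mathcal A$ be the convex set of pairs of continuous, convex, nondecreasing functions $f$ on $[0,a]$ and $g$ on $[0,b]$ such that
$$0\le f(0)=g(0)\le\xi_*,\qquad f(x)\vee g(y)\le\Pi^+(x,y)\quad\text{a.e.}\tag{2}$$
Let $h_{f,g}$ be the least $h\in\mathcal M$ with $\Pi_h\ge f\vee g$. Define
$$J(f,g)=\int_0^aS(f')+\int_0^bS(g')+\big[f(a)+g(b)-f(0)-\vartheta_1(f(a))-\vartheta_2(g(b))\big]\log p .$$

**Theorem C.** The functional $J$ attains its maximum on $\mathcal A$. Every subsequential limit in law of $h_n$ is almost surely of the form $h_{f,g}$, with $(f,g)$ a maximizer.

Since $S$ is strictly concave, a maximizer is determined by $f(a)$ and $g(b)$. So at most two real parameters can remain random.

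**Theorem D.** Suppose that the entry and exit directions are fixed periodic sequences, or that the model is free. Then $\vartheta_i(y)=\theta_iy$ for some $\theta_i\in[0,1]$. Put $m_i=p^{1-\theta_i}/(1-p^{1-\theta_i})\in(0,\infty]$.

- If $\theta_1+\theta_2=1$ and $am_1+bm_2<c$, then $h_n$ converges in law to the surface $h$ with
$$\Pi_h(x,y)=\xi+m_1x+m_2y,\qquad \xi\text{ uniform on }[0,\,c-am_1-bm_2].$$
- In every other case, $h_n$ converges in probability to a deterministic function.

Thus the free model has a random limit exactly when $r<c/(a+b+c)$. The scalar-product boundary conditions of [5], which have $(\theta_1,\theta_2)=(0,1)$, always give a deterministic limit.

For boundary conditions not covered by Theorems B–D, we do not determine which elements of $\mathcal E$ occur.

**Sources of ideas.** The guiding idea is that of Jensen and Varadhan [11], that non-entropic shocks cost a factor exponential in $n$. We use Seppäläinen's Bernoulli chain model [12], the correspondence between plane partitions and last passage percolation (see [13]), and the boundary sources of Baik and Rains [14]. Theorem C is in the spirit of the tangent method [15]. Lemma 6 uses monotone comparison of line ensembles, as in [16].

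## 2. The set of minimizers

The next lemma is a precise form of a statement in [1, §2].

**Lemma 1.** If $h_0,h_1\in\mathcal M$, then $\nabla h_0,\nabla h_1\in K$ almost everywhere on $\{h_0\ne h_1\}$.

*Proof.* Passing to the minimum and maximum, assume $\psi=h_1-h_0\ge0$. The function $h=(h_0+h_1)/2$ is also a minimizer, so $\sigma$ is affine on the segment $[\nabla h_0,\nabla h_1]$ almost everywhere. By (ST), at almost every point one of the following holds:

- (i) both gradients lie in $K$;
- (ii) they are equal and lie outside $K$;
- (iii) they are distinct and lie on the same leg.

For small $\epsilon>0$ put
$$k=\frac{h+\epsilon(x+y)\psi}{1+2\epsilon\psi}.$$
Differentiating $k=h+\epsilon(x+y-2k)\psi$ gives
$$\nabla k=\frac{q+2\epsilon\psi\,(\frac12,\frac12)}{1+2\epsilon\psi},\qquad q=\nabla h+\epsilon(x+y-2k)\nabla\psi\in[\nabla h_0,\nabla h_1].$$
So $k$ is admissible. Since $(\frac12,\frac12)\in K$, convexity gives $\sigma(\nabla k)\le\sigma(q)/(1+2\epsilon\psi)$. Also $\sigma(q)-\sigma(\nabla h)=O(\epsilon)$ uniformly, because $\sigma$ is bounded and is affine on the segment. Hence
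$$\Delta_\epsilon=\big(\sigma(\nabla k)-\sigma(\nabla h)\big)/\epsilon$$
is uniformly bounded above.

In case (i), and almost everywhere on $\{\psi=0\}$, we have $\Delta_\epsilon=0$. Suppose $\psi>0$. In case (ii), $\limsup\Delta_\epsilon\le-2\psi\,\sigma(\nabla h)<0$. In case (iii), $\nabla h$ lies in an open leg. The vector $\nabla k-\nabla h$ has tangential component $O(\epsilon)$ and inward component asymptotic to $\epsilon\psi$. By convexity and (ST), $\Delta_\epsilon\to-\infty$.

Since $\int_U\Delta_\epsilon\ge0$, the reverse Fatou lemma shows that (ii) and (iii) occur only on a null subset of $\{\psi>0\}$. ∎

## 3. Comparison with independent points

Let $\underline H\le\overline H$ be height functions on $V$ with the same boundary values. For a height function $H$ between them, call a corner $z$ *raised* if $H(z)>\underline H(z)$. Every unraised corner of $H$ is a corner of $\underline H$. The *floor measure* with floor $\underline H$ is the probability measure on the order interval $[\underline H,\overline H]$ proportional to $p^{\#\text{raised corners}}$.

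Let $\omega(z)$, $z\in\mathbb Z^2$, be independent Bernoulli$(p)$ variables.

**Lemma 2.** A floor measure can be realized as a function of $\omega$ conditioned on a decreasing event, in such a way that $\omega=1$ at every raised corner.

*Proof.* Put $H=\underline H$ on faces whose label is not in $V$. For $z\in V$ define recursively
$$H(z)=\max\{H(z-e_1),\,H(z-e_2),\,H(z-\mathbf 1)+\omega(z),\,\underline H(z)\}.$$
The event $\{H\le\overline H\}$ is decreasing in $\omega$.

On this event, (1) holds by induction on $z_1+z_2$. Indeed, $H(z-e_i)-H(z-\mathbf 1)\in\{0,1\}$. For an interior face $z-e_i$ this follows from (1) at the vertex $z-e_i$. For a boundary face it follows from $\underline H\le H\le\overline H$. The recursion then gives the remaining inequalities at $z$.

The recursion produces a given $H\in[\underline H,\overline H]$ exactly when $\omega=1$ at its raised corners and $\omega(z)=0$ wherever $H(z)=H(z-\mathbf 1)$. The number of vertices of the second kind is
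$$|V|-\sum_{z\in V}\big(H(z)-H(z-\mathbf 1)\big).$$
This does not depend on $H$, since the interior faces cancel. So the conditional law is the floor measure. ∎

By Harris's inequality, the conditioning can only lower the probability of an increasing event.

For $d\in\mathbb R_+^2$ write $|d|=d_1+d_2$ and
$$\ell(d)=\min_{q\in K}q\cdot d=\min_{q\in\Gamma}q\cdot d .$$
A *chain* is a sequence of points that is strictly increasing in both coordinates. Let $L(y,z)$ be the largest size of a chain in $\{\omega=1\}\cap\big((y_1,z_1]\times(y_2,z_2]\big)$.

**Lemma 3** (cf. [12]). For $x>0$ and nonzero $d\in\mathbb Z_+^2$,
$$\mathbb P\big(L(z-d,z)\ge\ell(d)+x\big)\le2e^{-x^2/(2|d|)}.$$

*Proof.* Take $z=d$, and let $(s,t)\in\Gamma$ attain $\ell(d)$. Put $H(0)=0$. Give $H$ independent Bernoulli$(s)$ increments on the horizontal axis and Bernoulli$(t)$ increments on the vertical axis. Extend $H$ by the recursion above, without the floor. Then $H(d)\ge L(0,d)$.

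One update sends the pair of increments $(1,1)$ to $(0,0)$, sends $(0,0)$ to $(1,1)$ with probability $p$, and otherwise changes nothing. It preserves the product law because $st=p(1-s)(1-t)$. So $H(d_1,0)$ and $H(d)-H(d_1,0)$ are binomial, with means $sd_1$ and $td_2$. Apply Hoeffding's inequality to each. ∎

Given $H$, a vertex $z$ and an integer $R$, walk backwards from $z$ as follows. At a corner, step by $-\mathbf 1$, which lowers $H$ by one. Elsewhere, step by $-e_1$ or $-e_2$ so that $H$ is unchanged. The corners passed form a chain. Thus, if all vertices within distance $R+1$ of $z$ lie in $V$, and all corners among them are raised, then
$$H(z)-H(z-d)\le L(z-d,z)\quad\text{for some }d\ge0\text{ with }|d|\in\{R,R+1\}.\tag{3}$$

**Proposition 4.** Suppose that $H_n$, conditionally on a possibly random $\underline H_n$, is distributed as a floor measure with floor $\underline H_n$. Let $(h,\underline h)$ be a subsequential limit in law of the rescaled pair. Then almost surely $h$ is the least element of $\mathcal M$ lying above $\underline h$.

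*Proof.* By Lemmas 2 and 3 and a union bound, with probability tending to one we have $L(z-d,z)\le\ell(d)+n^{2/3}$ for all rectangles in $V_n$. Pass to the limit in (3), using Skorokhod's representation. Almost surely, for each $z\in U$ with $h(z)>\underline h(z)$ and each small $\rho>0$, there is $d\ge0$ with
$$|d|=\rho,\qquad h(z)-h(z-d)\le\ell(d).\tag{4}$$

We have $h\ge\underline h$, and $h\in\mathcal M$ by (VP). Let $h_0$ be the least minimizer above $\underline h$, and suppose that $\max(h-h_0)>0$. Among the points attaining the maximum, choose $z$ with $z_1+z_2$ least.

By Lemma 1, $\nabla h_0\in K$ almost everywhere near $z$. Hence $h_0(z)-h_0(z-d)\ge\ell(d)$ for all small $d\ge0$. With $d$ as in (4), we get $(h-h_0)(z-d)\ge(h-h_0)(z)$. This contradicts the choice of $z$. ∎

**Proof of Theorem B.** Let $\underline H$ be a configuration without corners, so that $\underline H(z)=\max_i\underline H(z-e_i)$ on $V_n$. By induction, every configuration $H$ satisfies $H\ge\underline H$. All corners of $H$ are raised, since $\underline H$ has none. So the five-vertex measure is a floor measure.

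Every admissible function lies above any limit $\underline h$ of the rescaled floors. Indeed, from each point, the backward walk for $\underline H$ reaches the boundary at constant height, moving only west and south. Admissible functions cannot increase along such a curve.

Proposition 4 now gives $h_n\to h^-$. The half-turn gives the second statement. ∎

## 4. Proof of Theorem A

For $h\in\mathcal M$, let $X$ be the set of points at which $h$ is differentiable with gradient in $K\setminus\Gamma$, and at which the admissible functions do not all agree. Call $h$ *bad* if $X$ has positive measure.

We show that a bad $h$ has an open neighbourhood $\mathcal O_h$ such that, for every discretization, $\mathbb P(h_n\in\mathcal O_h)\le e^{-n}$ for large $n$.

**Step 1: a cone.** Let $z^0\in X$ be a density point of $X$. Consider the maximal segment in $U$ through $z^0$ in direction $\mathbf 1$. If $h(z^0+\lambda\mathbf 1)=h(z^0)+\lambda$ along the whole segment, then all admissible functions agree on it, since $s+t\le1$ on $\mathcal N$. So this equality fails for some $\lambda$. By the half-turn we may assume $\lambda>0$.

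Put $\varphi_0(z^0+d)=h(z^0)+\max(0,d_1,d_2)$. The function $\varphi_0-h$ is nondecreasing along every segment in $U$ starting at $z^0$. Both components of $\nabla h(z^0)$ are positive, so
$$\nabla h(z^0)\cdot d<\max(0,d_1,d_2)\quad\text{unless }d\in\mathbb R_+\mathbf 1.$$
Hence $h<\varphi_0$ on the boundary of a thin convex neighbourhood $Q\Subset U$ of the segment $[z^0,z^0+\lambda\mathbf 1]$. Subtracting a small constant from $\varphi_0$ gives a function $\varphi$ such that $h<\varphi$ on $\partial Q$, and $h>\varphi$ on a closed disc $D\subset Q$ centred at $z^0$.

**Step 2: reduction to a floor measure.** Let
$$\Phi(z)=k+\max(0,z_1-y_1,z_2-y_2)$$
be an integer approximation of $n\varphi(z/n)$. It is a height function. Let $V=nQ\cap\mathbb Z^2$. If $h_n$ is close enough to $h$, then $H\le\Phi$ on the boundary faces of $V$, and $H>\Phi$ on $nD$.

Condition on such boundary values and on $\underline H=H\wedge\Phi$. The possible $H$ form an order interval with least element $\underline H$.

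Suppose that $z$ is a corner of $\underline H$, of height $j$, but is not an unraised corner of $H$. Then $H(z-e_i)\ge j$ for some $i$, since otherwise (1) would make $z$ a corner of $H$ of height $j$. Thus $\Phi(z-e_i)=j-1$ and $\Phi(z)=j$, so
$$j=k+z_i-y_i .$$
A row or column of $V$ contains at most one corner of $\underline H$ of a given height. So there are only $O(n)$ such $z$.

The number of unraised corners therefore varies by $O(n)$ over the interval. Consequently the conditional law of $H$ has density at most $e^{Mn}$ with respect to the floor measure, where $M=M(r,Q)$.

**Step 3: too many long chains.** If $q\in K\setminus\Gamma$, then $q-\eta\mathbf 1\in K$ for some $\eta>0$. So $q\cdot d\ge\ell(d)+\eta|d|$ for all $d\ge0$. Hence there are $\epsilon>0$ and a set $X'\Subset\operatorname{int}D$ of positive measure such that
$$h(z)-h(z-d)\ge\ell(d)+4\epsilon|d|\qquad(z\in X',\ d\ge0,\ |d|\le\epsilon).$$
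For small $\rho$, choose at least $c_0\rho^{-2}$ points of $X'$ that are $5\rho$-separated. Here $c_0>0$ does not depend on $\rho$.

Suppose $\|h_n-h\|<\epsilon\rho$. Then all corners in $nD$ are raised. Apply (3) with $R=\lfloor\rho n\rfloor$ at the lattice point $z$ corresponding to each chosen point. For large $n$ we get
$$L(z-d,z)\ge\ell(d)+\epsilon\rho n\quad\text{for some }d\ge0\text{ with }|d|\in\{R,R+1\}.$$
These events are increasing and depend on disjoint sets of variables. By Lemma 3, each has probability at most $e^{-\epsilon^2\rho n/3}$ for large $n$. Lemma 2 and Step 2 give
$$\mathbb P(\|h_n-h\|<\epsilon\rho)\le\exp\Big(Mn-\frac{c_0\epsilon^2n}{3\rho}\Big).$$
Taking $\rho$ small gives $\mathcal O_h$.

**Conclusion.** Put $\mathcal E=\mathcal M\setminus\bigcup_{h\text{ bad}}\mathcal O_h$. This set is compact, and its elements have property 1. The part of $\mathcal M$ at distance at least $\delta$ from $\mathcal E$ is covered by finitely many $\mathcal O_h$. With (VP), this gives $\operatorname{dist}(h_n,\mathcal E)\to0$.

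At each point of $W$, a minimizer differs from $h^-$ or from $h^+$. By Lemma 1, every minimizer has gradient in $K$ almost everywhere on $W$. So property 1 implies property 2.

Finally, suppose that $h\in\mathcal E$ is the average of two minimizers. They agree off $W$. Their gradients agree almost everywhere on $W$, because $\nabla h$ is an extreme point of $K$ there. So they are equal, which is property 3. Non-extreme points are dense in any convex set with more than one point, so $\mathcal E$ is nowhere dense when $W\neq\emptyset$. ∎

## 5. Proof of Theorem C

### Last passage percolation

Translate the $k$th path by $-k\mathbf 1$. The paths become weakly ordered paths from $(A,0)$ to $(0,B)$. For a face $v\in[0,A-1]\times[0,B-1]$, let $\pi(v)$ count the translated paths southwest of $v$. Then
$$\pi(v)\ge k\iff H(v+k\mathbf 1)\ge k\qquad(1\le k\le C).$$
The map $H\mapsto\pi$ is a bijection onto nondecreasing arrays with values in $\{0,\dots,C\}$. It preserves order and $\ell^1$ distances. Its limit $h\mapsto\Pi_h$ preserves order and $L^1$ distances. So uniform convergence of height functions is equivalent to $L^1$ convergence of the rescaled arrays.

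Put $w(v)=\pi(v)-\max_i\pi(v-e_i)$, with $\pi=0$ outside the positive quadrant. This is the number of translated paths with a corner at $v$. Conversely $\pi(v)=T(0,v)$, where $T(v,v')$ is the largest sum of $w$ along an up-right path from $v$ to $v'$. Write
$$v_*=(A-1,B-1),\quad F(i)=\pi(i,0),\quad G(j)=\pi(0,j),\quad F_*=F(A-1),\quad G_*=G(B-1).$$

Path $k$ starts with a north step exactly when $k>F_*$. It ends with a west step exactly when $k>G_*$. Counting the corners at the end vertices, we find that the law of $w\ge0$ is proportional to
$$p^{\sum_vw(v)-E_1(F_*)-E_2(G_*)}\quad\text{on }\{T(0,v_*)\le C\}.\tag{5}$$
This also holds for the free model. There the total number of turns is $2\sum w+C-F_*-G_*$.

We use Johansson's theorem [17, Theorem 1.1]. For independent weights with $\mathbb P(w=k)=(1-p)p^k$, the passage time across an $xn\times yn$ rectangle, divided by $n$, tends to $\gamma(x,y)$ in probability. For each $\epsilon>0$ there is $c_0>0$ such that, for large $n$, this ratio is below $\gamma(x,y)-\epsilon$ with probability at most $e^{-c_0n^2}$.

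For $v\ge\mathbf 1$ put $\pi^*(v)=C-T(v,v_*)$. Let $\mathbb Q$ be the law of these independent geometric weights on $\{\mathbf 1\le v\le v_*\}$, conditioned on $\pi^*(\mathbf 1)\ge0$. Summing (5) over the weights in this rectangle gives
$$\mathbb P(F,G)=\frac{\Psi(F,G)}{Z}\;\mathbb Q\big(F(i)\le\pi^*(i,1),\ G(j)\le\pi^*(1,j)\text{ for all }i,j\ge1\big),\tag{6}$$
where
$$\Psi(F,G)=p^{F_*+G_*-F(0)-E_1(F_*)-E_2(G_*)}.$$
The term $F=G=0$ shows that $Z\ge1$. Also $\sum_{F,G}\Psi(F,G)\le e^{O(n)}$.

Under $\mathbb Q$, the array $C-\pi^*$, rotated by $180^\circ$, has law (5) with sides $A-1,B-1,C$ and $E_1=E_2=0$. That model has the corner-free configuration $w=0$. By Theorem B and the half-turn,
$$\pi^*(n\,\cdot)/n\to\Pi^+\quad\text{in }L^1,\text{ in }\mathbb Q\text{-probability}.\tag{7}$$

Formula (6) involves the very first row and column of $\pi^*$, which (7) does not control. The next two lemmas deal with this.

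**Lemma 5.** Under $\mathbb Q$, $\pi^*(\mathbf 1)/n\to\xi_*$ in probability. Moreover, for each $\epsilon>0$ there is $c_1>0$ such that $\mathbb Q\big(\pi^*(\mathbf 1)\ge n(\xi_*+\epsilon)\big)\le e^{-c_1n^2}$ for large $n$.

*Proof.* The lower bound on $\pi^*(\mathbf 1)$ is trivial if $\xi_*=0$. If $\xi_*>0$, the conditioning event has probability tending to one, and Johansson's law of large numbers applies.

For the upper bound, let $\mathbb P_0$ be the unconditioned law. Put $T=T(\mathbf 1,v_*)$ and $D=\{T\le C-n(\xi_*+\epsilon)\}$. Since $c-\xi_*\le\gamma(a,b)$, we have $\mathbb P_0(D)\le e^{-c_0n^2}$.

Split the rectangle into a fixed number $M\ge2$ of boxes, so small that the passage time across each is at most $\epsilon n$ with probability at least $1/2$. Let $D_j$ be the event that $D$ holds after the weights in box $j$ are set to zero. Then $D\subset\bigcap_jD_j$. Since $D_j$ is independent of box $j$, we have $\mathbb P_0(D_j)\le2\,\mathbb P_0(T\le C)$.

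The Loomis–Whitney inequality for product measures [18] gives
$$\mathbb P_0(D)^{M-1}\le\prod_j\mathbb P_0(D_j)\le\big(2\,\mathbb P_0(T\le C)\big)^M .$$
Hence $\mathbb Q(D)\le2\,\mathbb P_0(D)^{1/M}$. ∎

**Lemma 6.** Let $(f,g)\in\mathcal A$ and $\eta>0$. With $\mathbb Q$-probability tending to one,
$$\pi^*(i,1)\ge n\big(f(i/n)-\eta\big),\qquad\pi^*(1,j)\ge n\big(g(j/n)-\eta\big)\qquad\text{for all }i,j\ge1 .$$

*Proof.* We treat $f$. It is a uniform limit of maxima of finitely many affine minorants with positive slope. So it suffices to prove $\pi^*(i,1)\ge nl(i/n)-2\eta n$ for one affine $l\le f$ of slope $m>0$.

Let $k=\lfloor\delta n\rfloor$, where $\delta>0$ is chosen below. With probability tending to one,
$$\pi^*(1,1)\ge nl(1/n)-\eta n,\qquad \pi^*(i,k+1)\ge nl(i/n)-\eta n\quad\text{for all }i.\tag{8}$$
Lemma 5 gives the first bound, and also the second for small $i/n$. For the other $i$, use (7), the inequality $\Pi^+\ge f$, and the monotonicity of $\pi^*$.

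Apply the RSK correspondence to the rotated array of weights. For $0\le i\le A'=A-1$, let $\lambda(i)$ be the shape obtained from the first $i$ columns of the rotated array. Then
$$\lambda_1(i)=C-\pi^*(A-i,1),\qquad\lambda_{k+1}(i)\le C-\pi^*(A-i,k+1)\qquad(i\ge1).$$
The inequality holds because deleting the last row of an array removes a horizontal strip from its shape. Put $y=C-nl(A/n)+\eta n$, which is positive for large $n$. Then (8) gives
$$\lambda_1(A')\le y+mA',\qquad\lambda_{k+1}(i)\le y+mi\quad\text{for all }i.\tag{9}$$

By RSK, the probability of an interlacing sequence $\emptyset=\lambda(0)\prec\dots\prec\lambda(A')$ depends only on $\lambda(A')$. This remains true under $\mathbb Q$, since the conditioning involves only $\lambda_1(A')$. So, given their endpoints and the line $\lambda_{k+1}(\cdot)$, the top $k$ lines are uniform among interlacing arrays. Minima and maxima of interlacing arrays interlace. By Holley's inequality, this uniform law is therefore stochastically increasing in the endpoints and in the lower line.

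For comparison, let $\tilde\lambda(i)$ be the shapes of an independent array with $A'$ columns and $2k$ rows, whose entries are independent geometric variables of mean $m$. Apply Johansson's theorem with parameter $m/(1+m)$. If $\delta$ is small, then with probability tending to one
$$\tilde\lambda_1(i)\le mi+\eta n/4\quad\text{for all }i.$$
The shape $\tilde\lambda(i)$ has at most $2k$ parts, whose sum is $2kmi+o(n^2)$ uniformly in $i$. This sum is at most $k\tilde\lambda_1(i)+k\tilde\lambda_{k+1}(i)$. So, with probability tending to one,
$$\tilde\lambda_{k+1}(i)\ge mi-\eta n/2\quad\text{for all }i.$$

Shift $\tilde\lambda$ up by $\lceil y+\eta n/2\rceil$. By (9), its $(k+1)$st line and the endpoints of its top $k$ lines then dominate those of $\lambda$. Stochastic monotonicity gives $\lambda_1(i)\le y+mi+\eta n$ for all $i$, with probability tending to one. This is the required bound. ∎

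### The variational argument

The number of nondecreasing integer sequences with $N$ steps, a given start and total increase $I$ is
$$\binom{N+I-1}{I}=\exp\big(NS(I/N)+O(\log n)\big)\qquad(N,I=O(n)).\tag{10}$$
Put $J^*=\sup_{\mathcal A}J$.

**Lower bound.** Let $(f,g)\in\mathcal A$, and put $f_\eta=(f-2\eta)_+$ and $g_\eta=(g-2\eta)_+$. Take partitions of $[0,a]$ and $[0,b]$ on whose parts $f$ and $g$ vary by less than $\eta$. Consider all nondecreasing $F,G$ that equal $\lfloor nf_\eta\rfloor,\lfloor ng_\eta\rfloor$ at the rescaled partition points. They satisfy
$$F(i)\le n\big(f(i/n)-\eta\big)_+,\qquad G(j)\le n\big(g(j/n)-\eta\big)_+ .$$
By Lemma 6 and $\pi^*\ge0$, the $\mathbb Q$-factor in (6) tends to one uniformly over these pairs. By (10) and Jensen's inequality, $Z\ge\exp(nJ(f_\eta,g_\eta)-o(n))$. Letting $\eta\to0$ and optimizing over $(f,g)$ gives
$$Z\ge\exp\big(nJ^*-o(n)\big).\tag{11}$$

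**Upper bound.** Let $\mathcal X$ be the space of triples $(\xi,f,g)$, where $\xi\in[0,c]$ and $f,g$ are nondecreasing with values in $[\xi,c]$. It is compact when $f$ and $g$ carry the $L^1$ topology. Take $f,g$ left-continuous, with $f(0)=g(0)=\xi$. Extend $J$ to $\mathcal X$ using almost-everywhere derivatives. We regard the rescaled $(F(0),F,G)$ as a point of $\mathcal X$.

For each point of $\mathcal X$ and each $\epsilon>0$, there is a neighbourhood on which, for large $n$,
$$\sum\Psi(F,G)\le\exp\big(n(J(f,g)+\epsilon)\big).\tag{12}$$
To see this, take a fine partition whose interior points are continuity points of $f$. In a small neighbourhood, $F/n$ is close to $f$ at those points. Apply (10) on each part. As the mesh tends to zero,
$$\sum\Delta x\,S(\Delta f/\Delta x)\to\int S(f'),$$
because the difference quotients converge almost everywhere and are bounded in $L^1$, and $S(m)=o(m)$ at infinity. Each end interval contributes at most $\Delta x\,S(c/\Delta x)\to0$. In a small neighbourhood, $F_*/n$ cannot be much less than $f(a)$, and $k-E_1(k)$ is nondecreasing. This bounds the power of $p$. The same applies to $G$, which proves (12).

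**The limiting profiles.** Let $(h,\xi,f,g)$ be a joint subsequential limit in law. By (VP), $f\vee g\le\Pi_h\le\Pi^+$. By (6) and Lemma 5,
$$\mathbb P\big(F(0)\ge n(\xi_*+\epsilon)\big)\le e^{O(n)-c_1n^2}.$$
So (2) holds almost surely. By (11) and (12), every point of $\mathcal X$ with $J<J^*$ has a neighbourhood of vanishing probability. Hence $J(f,g)\ge J^*$ almost surely.

Let $\hat f,\hat g$ be the greatest convex minorants of $f,g$. Since $f,g$ are nondecreasing and lower semicontinuous, these minorants are continuous and nondecreasing, and have the same endpoint values as $f,g$. So $(\hat f,\hat g)\in\mathcal A$.

On $\{f=\hat f\}$ the derivatives agree almost everywhere. On each component of $\{f>\hat f\}$, the function $\hat f$ is affine and equals $f$ at the two ends. As $S$ is strictly increasing and strictly concave, Jensen's inequality gives $J(\hat f,\hat g)>J(f,g)$ unless $(f,g)=(\hat f,\hat g)$. Therefore $(f,g)$ lies in $\mathcal A$ and maximizes $J$.

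**The limiting surface.** Given $(F,G)$, the possible configurations form an order interval, whose least element is the array $F(i)\vee G(j)$. This array has $w(v)=0$ for $v\ge\mathbf 1$. Its corners are therefore corners, at the same height, of every configuration in the interval. So the number of unraised corners is constant, and the conditional law is a floor measure. Proposition 4 gives $h=h_{f,g}$. ∎

## 6. Proof of Theorem D

We first recall the stationary last passage model [14]. Suppose $\theta_1+\theta_2=1$ and $0<\theta_1<1$. Put $q_i=p^{1-\theta_i}$, so that $q_1q_2=p$. Take $w(0)=0$. Take the other weights independent and geometric, with parameter $q_1$ on the horizontal axis, $q_2$ on the vertical axis, and $p$ elsewhere. Let $\pi^0=T(0,\cdot)$.

The map
$$(I,I',w)\mapsto\big((I-I')_++w,\ (I'-I)_++w,\ I\wedge I'\big)$$
is an involution preserving $q_1^Iq_2^{I'}p^w$. Its first two coordinates describe how the increments of $\pi^0$ are updated. So the increments along any row are independent geometric variables of mean $m_1$, and those along any column are independent geometric variables of mean $m_2$. Hence, uniformly and in probability,
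$$\pi^0(nx,ny)/n\to m_1x+m_2y.\tag{13}$$

**The random case.** Assume $\theta_1+\theta_2=1$ and $am_1+bm_2<c$. Write $\pi=w(0)+\pi^0$. The functions $k\mapsto p^{\theta_ik-E_i(k)}$ are positive and periodic. Apart from these two factors, (5) is the stationary law of $\pi^0$ times counting measure in $w(0)$, restricted to
$$0\le w(0)\le C-\pi^0(v_*).$$
By (13), the total mass is of order $n$. So the law of $\pi^0$ has bounded density with respect to the stationary law, and (13) still holds.

Given $\pi^0$, the variable $w(0)$ has positive periodic weights on an interval of length $n(c-am_1-bm_2)+o(n)$. Thus $w(0)/n$ is asymptotically uniform, as claimed.

**The other cases.** By Theorem C, it suffices to show that if $J$ has two maximizers, then we are in the random case. Here
$$J=\int_0^a\!\big(S(f')+(1-\theta_1)f'\log p\big)+\int_0^b\!\big(S(g')+(1-\theta_2)g'\log p\big)+(1-\theta_1-\theta_2)f(0)\log p .$$
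By strict concavity of $S$, two maximizers differ by a nonzero constant. This forces $\theta_1+\theta_2=1$. The larger maximizer $(f,g)$ has $\xi=f(0)>0$.

For any $\mu_1,\mu_2\ge0$ and small $\epsilon>0$, the pair
$$(1-\epsilon)(f-\xi,\,g-\xi)+\epsilon(\mu_1x,\,\mu_2y)$$
lies below $(f,g)$, and hence in $\mathcal A$. Concavity gives $J(\mu_1x,\mu_2y)\le J(f,g)$. Since $S$ is unbounded, this excludes $\theta_i=1$. The two integrands then have their unique maxima at $m_1$ and $m_2$, so
$$f=\xi+m_1x,\qquad g=\xi+m_2y .$$

Since $\xi_*\ge\xi>0$, the event on which $\mathbb Q$ is conditioned has probability tending to one. So Lemma 6 also holds for unconditioned weights. In the stationary model it gives, for each $\eta>0$ and with probability tending to one,
$$\pi^0(v_*)=C+\max\Big\{\max_{i\ge1}\big(\pi^0(i,0)-\pi^*(i,1)\big),\ \max_{j\ge1}\big(\pi^0(0,j)-\pi^*(1,j)\big)\Big\}\le C-n\xi+2\eta n .$$
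By (13), $am_1+bm_2\le c-\xi<c$. This is the random case. ∎

### Consequence for the conjecture

It remains to check that deterministic limits occur with a nonempty neutral region. When $E_1=E_2=0$, the law (5) is a product measure conditioned on a decreasing event. Theorem B and Harris's inequality give $\Pi^-\le\gamma$. By the half-turn,
$$\Pi^+(x,y)\ge c-\gamma(a-x,b-y).$$
Comparing these bounds near $(a,0)$ shows that $W\ne\emptyset$ whenever $r^2<c/(a+b+c)$.

In that range, $(\theta_1,\theta_2)=(0,0)$ and $(1,1)$ give the two different deterministic limits $h^-$ and $h^+$, for the same macroscopic boundary data. So for every $r<1$ there are boundary conditions for which the conjecture of [1, 2] fails. By Theorem D, for every $r<1$ there are also boundary conditions for which the surface does stay random.
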